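\documentclass[10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand{\ko}{\mathbf{k}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Hom}{Hom}
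\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Quad}{Quad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Bounded $t$-structures and stability conditions]{Bounded $t$-structures and stability conditions for Jacobi-finite quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to autoequivalence, the bounded $t$-structures on the $3$-Calabi--Yau category of any Jacobi-finite quiver with potential: each of them is obtained from the standard one by a single tilt. We deduce that the autoequivalence group acts transitively on the connected components of the space of stability conditions. As an application, the moduli space of quadratic differentials in the Bridgeland--Smith theorem describes the whole space of stability conditions modulo autoequivalences, and not only one component. We also prove that every torsion subquotient of a $\tau$-rigid module over a finite dimensional Jacobian algebra is rigid.
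\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The category $\cD$ of dg modules with finite dimensional cohomology over the Ginzburg algebra $\Gamma$ of a quiver with potential $(Q,W)$ is a $3$-Calabi--Yau triangulated category (\cite{Ke11,KY11}). It has a standard heart $\md J$, where $J$ is the Jacobian algebra. The stability conditions with this heart lie in one connected component $\Stab^\circ(\cD)$ of Bridgeland's space $\Stab(\cD)$ (\cite{Br07}).

This distinguished component has been studied intensively. For Dynkin quivers it is contractible (\cite{QW18}). For quivers of triangulated surfaces, its quotient by autoequivalences is a moduli space of quadratic differentials (\cite{BS15}, see also \cite{KQ20}). Such results are proved by starting from the standard heart and tilting, so they say nothing about stability conditions which cannot be reached from it. This leaves two basic problems:
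\begin{itemize}
\item[{\rm (i)}] What are the bounded $t$-structures on $\cD$?
\item[{\rm (ii)}] Does $\Stab(\cD)$ have a component which is not a copy of $\Stab^\circ(\cD)$?
\end{itemize}

Both problems are solved when $\Gamma$ is silting-discrete, for instance in Dynkin type (\cite{AMY19,PSZ18}). There are related classifications for $A_n$-singularities (\cite{IUU10}) and for null categories of flops (\cite{HW22}). In the silting-discrete case every bounded heart has finite length, and this already fails for the Kronecker quiver. As far as we know, the problems were open in general, even for the quivers of surfaces.

The goal of this paper is to solve {\rm (ii)}, and to solve {\rm (i)} up to autoequivalence, whenever $J$ is finite dimensional. We make no assumption on the representation type, on the genericity of $W$, or on the existence of a reddening sequence. All acyclic quivers are included.

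Our tool is the cluster category $\cC=\per\Gamma/\cD$. Amiot proved that the two-term complexes form a fundamental domain for $\cC$ (\cite{Am09}), and Iyama--Yang extended her argument to general Verdier quotients (\cite{IY20}). We attach such a fundamental domain to an \emph{arbitrary} bounded heart $\cH$ of $\cD$, and lift the canonical cluster-tilting object $T\in\cC$ to it. The main point is that this lift is always the image of $\Gamma$ under an autoequivalence. The two main results are the following.

\medskip
(A) Let $\Lift(T)$ be the set of isomorphism classes of silting objects of $\per\Gamma$ whose image in $\cC$ is isomorphic to $T$. Then tilting gives a bijection (Theorem~\ref{thm: classification})
\[
\bigsqcup_{U\in\Lift(T)}\{\text{torsion pairs in }\md\End(U)\}\ \overset{\sim}{\longrightarrow}\ \{\text{bounded $t$-structures on }\cD\},
\]
and all elements of $\Lift(T)$ are images of $\Gamma$ under autoequivalences. Hence, up to autoequivalence, every bounded heart of $\cD$ is a tilt of $\md J$.

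\medskip
(B) The group $\Aut(\cD)$ acts transitively on the connected components of $\Stab(\cD)$ (Theorem~\ref{thm: transitive}). In particular,
\[
\text{$\Stab(\cD)/\Aut(\cD)$ is connected.}
\]
For surfaces, this identifies the whole quotient with the space of quadratic differentials of \cite{BS15} (Corollary~\ref{cor: surfaces}).

\medskip
We also describe how the lift changes under a tilt (Theorem~\ref{thm: change}). This shows that the torsion subquotients of $\tau$-rigid $J$-modules have no self-extensions (Corollary~\ref{cor: rigid}).

We do \emph{not} prove that $\Stab(\cD)$ itself is connected. Our results reduce that question to one about the set $\Lift(T)$ (see Subsection~\ref{subsec: conjecture}).

\section*{Notions and Conventions}

Here we fix the setting and collect the standard facts which we use. The base field $\ko$ is algebraically closed. We write $(-)^*$ for the $\ko$-dual and $\langle\,\cdot\,\rangle$ for the extension closure.

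\subsection*{Calabi--Yau dg algebras}
For a dg algebra $\Gamma$, let $D(\Gamma)$ be its derived category, let $\per\Gamma=\thick(\Gamma)$, and let $\cD\subset D(\Gamma)$ be the subcategory of objects with finite dimensional total cohomology. Throughout the paper we assume:
\begin{enumerate}
\item[{\rm (CY1)}] $H^p(\Gamma)$ is finite dimensional for all $p$ and vanishes for $p>0$;
\item[{\rm (CY2)}] $\cD\subset\per\Gamma$;
\item[{\rm (CY3)}] $\Hom(N,X)\simeq\Hom(X,N[3])^*$, functorially in $N\in\cD$ and $X\in\per\Gamma$.
\end{enumerate}
These conditions hold for the complete Ginzburg algebra of every quiver with potential whose Jacobian algebra is finite dimensional (\cite{Am09,Ke11,KY11}).

Set $J=H^0(\Gamma)$. The standard $t$-structure on $\cD$ is bounded and has heart $\cA=\md J$. The simple modules $S_1,\ldots,S_n$ generate $\cD$, and their classes form a basis of $K_0(\cD)$. We write $\tau_{\le p}$ and $\tau_{>p}$ for the standard truncations. For $X\in\per\Gamma$, we have $\tau_{>p}X\in\cD$ by (CY1), and hence $\tau_{\le p}X\in\per\Gamma$ by (CY2). Moreover, for $p\gg0$ depending on $X$,
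\begin{equation}\label{eq: perfect}
\Hom(X,Y)=0\quad\text{whenever $H^k(Y)=0$ for all $k>-p$.}
\end{equation}

An object $U\in\per\Gamma$ is \emph{presilting} if $\Hom(U,U[k])=0$ for all $k>0$, and \emph{silting} if in addition $\thick(U)=\per\Gamma$. By derived Morita theory (\cite{Ke94}), a silting object $U$ defines a bounded $t$-structure on $\cD$ with heart
\[
\cA_U=\{N\in\cD\mid\Hom(U,N[k])=0\text{ for }k\ne0\}\simeq\md\End(U).
\]
Its $k$-th cohomology functor is $\Hom(U,-[k])$.

\subsection*{Tilts}
A \emph{bounded heart} is the heart of a bounded $t$-structure on $\cD$. Let $\mathcal B$ be a bounded heart. The assignment
\begin{equation}\label{eq: tilt}
(\cT,\cF)\longmapsto\cH=\langle\cF,\cT[-1]\rangle
\end{equation}
is a bijection from the torsion pairs in $\mathcal B$ onto the bounded hearts $\cH\subset\langle\mathcal B,\mathcal B[-1]\rangle$, and $(\cF,\cT[-1])$ is a torsion pair in $\cH$ (\cite{HRS96}, \cite[Lemma 1.1.2]{Po07}). We call such an $\cH$ a \emph{tilt} of $\mathcal B$.

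\subsection*{Stability conditions}
Fix a norm $\|\cdot\|$ on $K_0(\cD)\otimes\mathbb R$. A stability condition $\sigma=(Z,\cP)$ on $\cD$ (\cite{Br07}) is always required to have the \emph{support property} (\cite{KS08}): there is $C>0$ with $\|E\|\le C|Z(E)|$ for all semistable $E$. The \emph{mass} $m(E)$ is the sum of $|Z|$ over the Harder--Narasimhan factors of $E$. Thus $\|E\|\le C\,m(E)$ for all $E\in\cD$. We use the following facts.
\begin{enumerate}
\item[{\rm (S1)}] A stability condition is the same as a bounded heart $\cP(0,1]$ with a stability function having the Harder--Narasimhan and support properties. The former holds if there is no infinite chain of subobjects $E_1\supset E_2\supset\cdots$ with strictly increasing phases, and no infinite chain of quotients with strictly decreasing phases (\cite[Propositions 2.4 and 5.3]{Br07}).
\item[{\rm (S2)}] A family $(Z_s,\cP_s)$ is continuous if $Z_s$ is continuous and $\cP_s$ is continuous for the metric
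\[
d(\cP,\cP')=\inf\{\eta\ge0\mid\cP(\phi)\subset\cP'[\phi-\eta,\phi+\eta]\text{ for all }\phi\}
\]
(\cite[\S6]{Br07}). In particular, rotating all phases does not change the connected component.
\item[{\rm (S3)}] For a silting object $U$, the stability conditions with heart $\cA_U$ form a non-empty connected subset $\mathsf C(U)\subset\Stab(\cD)$ (\cite[Lemma 5.2]{Br09}).
\end{enumerate}
We denote by $\Stab^\circ(\cD)$ the component containing $\mathsf C(\Gamma)$.

\section{Fundamental domains attached to bounded hearts}\label{sec: domain}

In this section we show that every bounded heart determines a fundamental domain for the cluster category. The arguments follow those of \cite{Am09,IY20}. We give them in full, since our heart is not assumed to come from a silting object.

\subsection{The cluster category}
Let $\cC=\per\Gamma/\cD$ be the Verdier quotient, let $\pi\colon\per\Gamma\to\cC$ be the projection, and set $T=\pi\Gamma$. We call the cone of a morphism in $\add\Gamma$ a \emph{two-term} object. An object $Y\in\cC$ is \emph{rigid} if $\Hom_\cC(Y,Y[1])=0$.

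\begin{theorem}[\cite{Am09}, {\cite[\S5]{IY18}}]\label{thm: Amiot}
The category $\cC$ is $\Hom$-finite and $2$-Calabi--Yau, and $T$ is a cluster-tilting object with endomorphism algebra $J$. In particular $T$ is rigid. Every object of $\cC$ is isomorphic to the image of a two-term object.
\end{theorem}

\subsection{The subcategory $\cL_\cH$}
Fix a bounded $t$-structure $(\cD^{\le0},\cD^{\ge0})$ on $\cD$, with heart $\cH$ and truncations $\tau^\cH$.

\begin{definition}
We set $\cL_\cH=\cU_\cH\cap\cV_\cH$, where
\[
\cU_\cH=\{X\in\per\Gamma\mid\Hom(X,\cD^{\ge1})=0\},\qquad
\cV_\cH=\{X\in\per\Gamma\mid\Hom(\cD^{\le1},X)=0\}.
\]
\end{definition}

Both $\cU_\cH$ and $\cV_\cH$ are closed under extensions and direct summands, and
\[
\cU_\cH[1]\subset\cU_\cH,\qquad\cV_\cH[-1]\subset\cV_\cH,\qquad
\cU_\cH\cap\cD=\cD^{\le0},\qquad\cD^{\ge2}\subset\cV_\cH.
\]
By (CY3), we have $X\in\cV_\cH$ if and only if $\Hom(X,\cD^{\le-2})=0$. Hence
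\begin{equation}\label{eq: L}
\cL_\cH=\{X\in\per\Gamma\mid\Hom(X,N[k])=0\text{ for all }N\in\cH\text{ and }k\ne0,1\}.
\end{equation}
For instance, every two-term object lies in $\cL_\cA$.

Choose $r$ such that all $S_i$ lie in $\cD^{\ge-r}\cap\cD^{\le r}$. Taking orthogonals, we see that objects of $\cD^{\ge1}$ have no standard cohomology in degrees $\le-r$, and objects of $\cD^{\le0}$ have none in degrees $>r$. Together with \eqref{eq: perfect}, this gives, for every $X\in\per\Gamma$,
\begin{equation}\label{eq: deep}
\tau_{\le-p}X\in\cU_\cH\quad\text{and}\quad X[-p]\in\cV_\cH\qquad\text{for }p\gg0.
\end{equation}

\begin{lemma}\label{lem: truncation}
Every $X\in\per\Gamma$ fits into a triangle $X'\to X\to N\to X'[1]$ with $X'\in\cU_\cH$ and $N\in\cD^{\ge1}$. If $X\in\cV_\cH$, then $X'\in\cL_\cH$.
\end{lemma}

\begin{proof}
Take $p\gg0$, set $N=\tau^\cH_{\ge1}\tau_{>-p}X$, and complete the natural map $X\to N$ to a triangle. By the octahedral axiom, $X'$ is an extension of $\tau_{\le-p}X$ and $\tau^\cH_{\le0}\tau_{>-p}X$. Both lie in $\cU_\cH$. The object $X'$ is also an extension of $X$ and $N[-1]\in\cD^{\ge2}\subset\cV_\cH$, which gives the second assertion.
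\end{proof}

\begin{lemma}\label{lem: Hom}
Let $X\in\cU_\cH$ and $Y\in\cV_\cH$.
\begin{enumerate}
\item[{\rm (a)}] The map $\pi\colon\Hom(X,Y[k])\to\Hom_\cC(\pi X,\pi Y[k])$ is injective for $k\le1$ and bijective for $k\le0$.
\item[{\rm (b)}] $\Hom(Y,X[k])=0$ for $k\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $X\in\cU_\cH$, every morphism from $X$ to an object $N\in\cD$ factors through $\tau^\cH_{\le0}N$. A morphism $X\to Y[k]$ killed by $\pi$ factors through an object of $\cD$, hence through an object of $\cD^{\le0}$. It vanishes if $k\le1$, because $\Hom(\cD^{\le0},Y[k])=\Hom(\cD^{\le k},Y)=0$.

For surjectivity we may assume $k=0$, as $\cV_\cH[-1]\subset\cV_\cH$. Write a morphism $\pi X\to\pi Y$ as $\pi(s)^{-1}\pi(f)$, where $f\colon X\to Y'$ and
\[
Y\overset{s}{\longrightarrow}Y'\overset{u}{\longrightarrow}N\longrightarrow Y[1]
\]
is a triangle with $N\in\cD$. Let $\iota\colon A=\tau^\cH_{\le0}N\to N$ be the natural map. Then $uf=\iota a$ for some $a\colon X\to A$. Since $\Hom(A,Y[1])=0$, we have $\iota=ub$ for some $b\colon A\to Y'$. Thus $u(f-ba)=0$, and $f-ba=sg$ for some $g\colon X\to Y$. As $\pi(ba)=0$, we obtain $\pi(s)^{-1}\pi(f)=\pi(g)$.

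(b) Take $p\gg0$. Then $\Hom(Y,(\tau_{\le-p}X)[k])=0$ by \eqref{eq: perfect}. The object $\tau_{>-p}X$ is an extension of $X$ and $(\tau_{\le-p}X)[1]$, so it lies in $\cU_\cH\cap\cD=\cD^{\le0}$. Hence $(\tau_{>-p}X)[k]\in\cD^{\le-2}$ receives no non-zero morphism from $Y$. The assertion follows from the truncation triangle of $X[k]$.
\end{proof}

\begin{proposition}\label{prop: domain}
The functor $\pi\colon\cL_\cH\to\cC$ is an equivalence of additive categories. If $X\in\cL_\cH$ and $\pi X$ is rigid, then $X$ is presilting.
\end{proposition}

\begin{proof}
Full faithfulness and the last assertion follow from Lemma~\ref{lem: Hom}. Let $Y\in\cC$, and choose $p$ with $\Gamma[1-p]\in\cV_\cH$ by \eqref{eq: deep}. By Theorem~\ref{thm: Amiot}, we have $Y[p]\simeq\pi X$ for a two-term object $X$. Then $X[-p]\in\cV_\cH$. Applying Lemma~\ref{lem: truncation} to $X[-p]$, we get an object of $\cL_\cH$ whose image is isomorphic to $Y$.
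\end{proof}

We call the object of $\cL_\cH$ corresponding to $Y\in\cC$ the \emph{$\cH$-lift} of $Y$.

\section{Classification of bounded $t$-structures}\label{sec: classification}

In this section we prove that the $\cH$-lift of $T$ is the image of $\Gamma$ under an autoequivalence, and derive the classification. We keep the heart $\cH$ and denote the $\cH$-lift of $T$ by $U$. It is presilting by Proposition~\ref{prop: domain}.

\subsection{The lift of the cluster-tilting object}
A Ginzburg algebra can be recovered from its dg cluster category by truncation; this idea is used in \cite{HK24}. The same procedure applies to $U$.

\begin{lemma}\label{lem: dg}
The derived endomorphism algebra $\Gamma_U$ of $U$ is connected to $\Gamma$ by a chain of quasi-isomorphisms of dg algebras.
\end{lemma}

\begin{proof}
Let $\cC_{\rm dg}$ be the dg quotient of the dg category of cofibrant perfect dg modules by the full subcategory of those lying in $\cD$ (\cite{Dr04}). Then $H^k\cC_{\rm dg}(X,Y)=\Hom_\cC(\pi X,\pi Y[k])$. The quotient functor gives a morphism of dg algebras $\Gamma_U\to\cC_{\rm dg}(U,U)$. By Lemma~\ref{lem: Hom}~(a), it is bijective on $H^k$ for $k\le0$. Since $U$ is presilting, both maps in
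\[
\Gamma_U\longleftarrow\tau_{\le0}\Gamma_U\longrightarrow\tau_{\le0}\,\cC_{\rm dg}(U,U)
\]
are quasi-isomorphisms. The same argument for $\Gamma\in\cL_\cA$ connects $\Gamma$ to $\tau_{\le0}\,\cC_{\rm dg}(\Gamma,\Gamma)$. Finally, $U$ and $\Gamma$ are isomorphic in $H^0\cC_{\rm dg}=\cC$. Hence their endomorphism dg algebras in $\cC_{\rm dg}$ are connected by quasi-isomorphisms, and so are the truncations of these algebras.
\end{proof}

\begin{proposition}\label{prop: auto}
There is an autoequivalence $F$ of $D(\Gamma)$ with $F(\Gamma)\simeq U$. It restricts to autoequivalences of $\per\Gamma$ and of $\cD$. In particular, $U$ is silting and $\cA_U=F(\cA)$.
\end{proposition}

\begin{proof}
Identify $D(\Gamma_U)$ with $D(\Gamma)$ by Lemma~\ref{lem: dg}. Since $U$ is compact, the derived tensor product with $U$ is a fully faithful functor $F\colon D(\Gamma)\to D(\Gamma)$ with $F(\Gamma)\simeq U$ (\cite{Ke94}). Its right adjoint $G$ satisfies $GF\simeq\mathrm{id}$ and $H^k(GX)=\Hom(U,X[k])$. As $U$ is perfect, $G(\cD)\subset\cD$.

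\smallskip
\noindent(Step 1: $F(\cD)\subset\cD$.) Let $N\in\cD$. By (CY2), the object $Y=FN$ is perfect. By \eqref{eq: deep} and Lemma~\ref{lem: Hom}~(a), applied to the hearts $\cH$ and $\cA$, we have for $k\ll0$
\[
0=H^k(N)\simeq\Hom(U,Y[k])\simeq\Hom_\cC(T,\pi Y[k])\simeq\Hom(\Gamma,Y[k])=H^k(Y).
\]
Thus $Y\in\cD$.

\smallskip
\noindent(Step 2: $F(\cD)=\cD$.) By Step 1 and $GF\simeq\mathrm{id}$, the functor $G$ induces a surjective endomorphism of $K_0(\cD)\simeq\Z^n$. Such an endomorphism is injective, so $GS_i\ne0$ for every $i$. Complete the counit to a triangle
\[
FGS_i\longrightarrow S_i\longrightarrow N_i\longrightarrow FGS_i[1]
\]
in $\cD$. Then $GN_i=0$, and (CY3) gives
\[
\Hom(N_i,FGS_i[1])\simeq\Hom(FGS_i,N_i[2])^*\simeq\Hom(GS_i,GN_i[2])^*=0.
\]
So the triangle splits. Since $S_i$ is indecomposable and $FGS_i\ne0$, we get $S_i\simeq FGS_i$. The $S_i$ generate $\cD$, and hence $F(\cD)=\cD$.

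\smallskip
\noindent(Step 3: $F$ is an equivalence.) By Step 2, we have $\cD\subset F(\per\Gamma)=\thick(U)$. Since $\pi U\simeq\pi\Gamma$, there are morphisms $U\to X\leftarrow\Gamma$ whose cones lie in $\cD$. Therefore $\Gamma\in\thick(U)$. Thus $U$ is a compact generator and $F$ is an equivalence.
\end{proof}

\subsection{The classification}
Recall that $\Lift(T)$ is the set of isomorphism classes of silting objects $U$ with $\pi U\simeq T$.

\begin{theorem}\label{thm: classification}\hfill
\begin{enumerate}
\item[{\rm (a)}] For every bounded heart $\cH$, there are a unique $U\in\Lift(T)$ and a unique torsion pair $(\cT,\cF)$ in $\cA_U$ such that $\cH=\langle\cF,\cT[-1]\rangle$.
\item[{\rm (b)}] Every $U\in\Lift(T)$ is of the form $F(\Gamma)$ for an autoequivalence $F$ of $D(\Gamma)$.
\end{enumerate}
In particular, every bounded heart of $\cD$ is the image of a tilt of $\md J$ under an autoequivalence of $\cD$.
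\end{theorem}

\begin{proof}
Let $U$ be a silting object. By \eqref{eq: L}, we have
\begin{equation}\label{eq: tilt iff}
U\in\cL_\cH\iff\cH\subset\langle\cA_U,\cA_U[-1]\rangle\iff\text{$\cH$ is a tilt of $\cA_U$}.
\end{equation}
By Propositions~\ref{prop: domain} and~\ref{prop: auto}, exactly one element of $\Lift(T)$ lies in $\cL_\cH$. Together with the bijection \eqref{eq: tilt}, this proves (a). Any $U\in\Lift(T)$ is the $\cA_U$-lift of $T$, so (b) follows from Proposition~\ref{prop: auto}.
\end{proof}

\begin{corollary}\label{cor: simple}
Up to an autoequivalence of $D(\Gamma)$, the following hold.
\begin{enumerate}
\item[{\rm (a)}] Every silting object is two-term.
\item[{\rm (b)}] Every simple object of a bounded heart is a $J$-module. In particular, this holds for every object which is stable for some stability condition.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $V$ be silting. We may assume that $\cA_V[-1]$ is a tilt of $\cA$. Then $\cA$ is a tilt of $\cA_V$, so $V\in\cL_\cA$ by \eqref{eq: tilt iff}. All objects of $\cL_\cA$ are two-term, by Theorem~\ref{thm: Amiot} and Proposition~\ref{prop: domain}.

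(b) A simple object of $\langle\cF,\cT[-1]\rangle$ lies in $\cF$ or in $\cT[-1]$. A stable object of phase $\phi$ is simple in $\cP(\phi-1,\phi]$.
\end{proof}

\begin{example}\hfill
\begin{enumerate}
\item[{\rm (a)}] For the quiver $A_1$, we have $\Gamma=\ko[t]$ with $\deg t=-2$ and $\Lift(T)=\{\Gamma[2j]\mid j\in\Z\}$. The two torsion pairs in $\cA[2j]$ give the hearts $\cA[2j]$ and $\cA[2j-1]$.
\item[{\rm (b)}] For any acyclic quiver $Q$, every bounded $t$-structure on $\cD$ comes, up to autoequivalence, from a torsion pair in $\md\ko Q$.
\item[{\rm (c)}] For an unpunctured surface, $J$ is a gentle algebra. Its torsion pairs are classified in \cite{CD20}, so the classification becomes combinatorial.
\end{enumerate}
\end{example}

\section{Change of the lift under tilting}\label{sec: change}

In this section we compare the lifts attached to two hearts which differ by one tilt. Let $\cH$ and $\cH'$ be bounded hearts whose aisles satisfy
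\begin{equation}\label{eq: nested}
\cD^{\le-1}\subset\cD'^{\le0}\subset\cD^{\le0}.
\end{equation}
Then $\cU_{\cH'}\subset\cU_\cH$ and $\cV_\cH\subset\cV_{\cH'}$.

\begin{theorem}\label{thm: change}
Let $X$ and $X'$ be the $\cH$-lift and the $\cH'$-lift of $Y\in\cC$.
\begin{enumerate}
\item[{\rm (a)}] There is a triangle $X'\to X\to N\to X'[1]$ with $N\in\cH\cap\cH'[-1]$.
\item[{\rm (b)}] If $Y$ is rigid, then $\Hom(X,N[1])=0$ and $\Hom(N,N[1])=0$.
\item[{\rm (c)}] Suppose that $Y$ is rigid and $N\simeq S^{\oplus a}$ with $a\ge1$ and $\End(S)=\ko$. Then $S$ is spherical, and $X'$ is the image of $X$ under the inverse spherical twist along $S$ \textup{(\cite{ST01})}.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Apply Lemma~\ref{lem: truncation} for $\cH'$ to $X\in\cV_{\cH'}$. We get the triangle, with $N\in\cD'^{\ge1}$. As an extension of $X$ and $X'[1]$, the object $N$ lies in $\cU_\cH\cap\cD=\cD^{\le0}$. By \eqref{eq: nested}, we have $\cD^{\le0}\cap\cD'^{\ge1}=\cH\cap\cH'[-1]$.

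(b) The triangle yields the exact sequences
\begin{align*}
\Hom(X,X[1])&\to\Hom(X,N[1])\to\Hom(X,X'[2]),\\
\Hom(X,X[1])&\to\Hom(X',X[1])\to\Hom(N,X[2])\simeq\Hom(X,N[1])^*,\\
\Hom(X',X[1])&\to\Hom(X',N[1])\to\Hom(X',X'[2]),\\
\Hom(X',N[1])&\to\Hom(N,N[2])\to\Hom(X,N[2]).
\end{align*}
We have $\Hom(X,X[1])=0$ by Proposition~\ref{prop: domain}. The last terms of the first, third and fourth rows vanish by Lemma~\ref{lem: Hom}~(b). Hence the four middle terms vanish, one after another. Finally, $\Hom(N,N[1])\simeq\Hom(N,N[2])^*$.

(c) By (b) and (CY3), the object $S$ is spherical. By (b) and \eqref{eq: L}, we have $\Hom(X,S[k])=0$ for $k\ne0$. Since $\Hom(X',S)=\Hom(X',S[-1])=0$, the map $\Hom(N,S)\to\Hom(X,S)$ is bijective. Thus $X\to N$ is the coevaluation $X\to\mathbf{R}\!\Hom(X,S)^*\otimes S$, whose cocone is the inverse twist of $X$.
\end{proof}

\begin{corollary}\label{cor: rigid}
Let $M$ be a $\tau$-rigid $J$-module, for instance $M=J$. Let $(\cT_j,\cF_j)$ $(j=1,2)$ be torsion pairs in $\md J$ with $\cT_2\subset\cT_1$, and let $t_jM$ be the torsion submodules of $M$. Then $N=t_1M/t_2M$ satisfies $\Ext^1_J(N,N)=0$. In particular, no Harder--Narasimhan factor of $M$ has self-extensions.
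\end{corollary}

\begin{proof}
By \cite[Theorem 4.1]{AIR14}, we have $M\simeq\Hom_\cC(T,Y)$ for a rigid object $Y$. Hence $M\simeq H^0(X)$ for the $\cA$-lift $X$ of $Y$. Let $X_j$ be the lift of $Y$ for the heart $\cH_j=\langle\cF_j[1],\cT_j\rangle$.

Since $X_j\in\cU_{\cH_j}$, it has no cohomology in positive degrees and $H^0(X_j)\in\cT_j$. Theorem~\ref{thm: change}~(a) for $(\cA,\cH_j)$ shows that $H^0(X_j)$ is a submodule of $M$ with quotient in $\cF_j$. So $H^0(X_j)\simeq t_jM$.

Now apply the theorem to $(\cH_1,\cH_2)$. It gives an exact sequence $0\to H^0(X_2)\to H^0(X_1)\to N'\to0$, where $N'\in\cT_1\cap\cF_2$ has no self-extensions. This is the torsion sequence of $t_1M$ for $(\cT_2,\cF_2)$, and hence $N'\simeq N$.
\end{proof}

\section{Application to stability conditions}\label{sec: stability}

In this section we connect an arbitrary stability condition to $\mathsf C(U)$ for some $U\in\Lift(T)$. After a small rotation, we keep the heart and the imaginary part of the central charge fixed and move the real part along a ray. Deformations with fixed imaginary part are standard (see \cite{Ba19}). The lift $U$ supplies a direction in which the deformation never degenerates.

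\subsection{Deformation to a heart of finite length}

\begin{lemma}\label{lem: rotate}
Every stability condition has a rotation $\sigma=(Z,\cP)$ for which there are $U\in\Lift(T)$ and $0<\varepsilon<1/2$ such that
\begin{equation}\label{eq: good}
\text{$\cP(0,1]$ is a tilt of $\cA_U$}\qquad\text{and}\qquad\cP(1-\varepsilon,1+\varepsilon]\subset\cA_U.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the given slicing, let $\cH=\mathcal Q(0,1]$, and let $U$ be the $\cH$-lift of $T$. Theorem~\ref{thm: change}~(a) with $\cH'=\cH[1]$ gives a triangle $U'\to U\to M\to U'[1]$ with $M\in\cH$ and $\Hom(U',\cH)=0$.

Choose $\varepsilon$ such that all Harder--Narasimhan phases of $M$ are larger than $2\varepsilon$. For $E\in\mathcal Q(0,2\varepsilon]$ we have $\Hom(M,E)=0$, and therefore $\Hom(U,E)=0$. By \eqref{eq: L}, this means $E[1]\in\cA_U$. Thus
\[
\mathcal Q(1,1+2\varepsilon]\subset\cA_U\qquad\text{and}\qquad\mathcal Q(\varepsilon,1+\varepsilon]\subset\langle\cA_U,\cH\rangle\subset\langle\cA_U,\cA_U[-1]\rangle.
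\]
It remains to set $\cP(\phi)=\mathcal Q(\phi+\varepsilon)$.
\end{proof}

Fix $\sigma$, $U$ and $\varepsilon$ as in \eqref{eq: good}, and put $\cH=\cP(0,1]$. Let $\ell\colon K_0(\cD)\to\Z$ be the homomorphism which sends each object of $\cA_U$ to its length. For $s\ge0$ we set
\[
Z_s=Z-s\ell.
\]

\begin{proposition}\label{prop: path}
For every $s\ge0$, the pair $\sigma_s=(Z_s,\cH)$ is a stability condition, and the map $s\mapsto\sigma_s$ is continuous.
\end{proposition}

\begin{proof}
We have $\im Z_s=\im Z$. If $0\ne E\in\cH$ and $\im Z(E)=0$, then $E\in\cP(1)\subset\cA_U$, so $Z_s(E)\le Z(E)<0$. Hence $Z_s$ is a stability function on $\cH$. We write $\phi_s\in(0,1]$ for its phase. Masses are always taken with respect to $\sigma$.

The $\sigma$-Harder--Narasimhan filtration cuts each $E\in\cH$ into a subobject $E_1$, a subquotient $E_2$ and a quotient $E_3$, with
\[
E_1\in\cP(1-\varepsilon,1],\qquad E_2\in\cP(\varepsilon,1-\varepsilon],\qquad E_3\in\cP(0,\varepsilon].
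\]
By \eqref{eq: good}, we have $\ell(E_1)\ge0$ and $\ell(E_3)\le0$. With $c=\min(\cos\pi\varepsilon,\sin\pi\varepsilon)>0$, it follows that
\begin{equation}\label{eq: mass}
\begin{aligned}
c\,m(E_1)&\le-\re Z(E_1)\le-\re Z_s(E_1),\\
c\,m(E_2)&\le\im Z(E_2)\le\im Z(E),\\
c\,m(E_3)&\le\re Z(E_3)\le\re Z_s(E_3).
\end{aligned}
\end{equation}
Let $A$ be a non-zero subobject or quotient of $E$, and suppose $\im Z(E)>0$. Since $0\le\im Z(A)\le\im Z(E)$, we have
\begin{equation}\label{eq: real part}
\begin{aligned}
\re Z_s(A)&\le|Z_s(E)|&&\text{if }\phi_s(A)\ge\phi_s(E),\\
-\re Z_s(A)&\le|Z_s(E)|&&\text{if }\phi_s(A)\le\phi_s(E).
\end{aligned}
\end{equation}

\smallskip
\noindent(Harder--Narasimhan property.) Fix $s$ and $0\ne E\in\cH$. We claim that the subobjects $A\subset E$ with $\phi_s(A)>\phi_s(E)$ have only finitely many classes in $K_0(\cD)$. If there is such an $A$, then $\im Z(E)>0$.

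We have $A_1\subset E_1$, and $E_1/A_1\in\cP(1-\varepsilon,1]$ because this subcategory is closed under quotients in $\cH$. Hence $-\re Z(A_1)\le-\re Z(E_1)$. Also $\im Z(A)\le\im Z(E)$. By \eqref{eq: mass}, the masses of $A_1$ and $A_2$ are bounded independently of $A$, and so are their classes. By \eqref{eq: real part},
\[
\re Z_s(A_3)=\re Z_s(A)-\re Z_s(A_1)-\re Z_s(A_2)
\]
is bounded from above. So the class of $A_3$ is bounded by \eqref{eq: mass}, which proves the claim.

Passing to kernels, the quotients of $E$ of smaller phase also have finitely many classes. Hence both chain conditions in (S1) hold.

\smallskip
\noindent(Support property.) Let $E\in\cH$ be $Z_s$-semistable. If $\im Z(E)>0$, we apply \eqref{eq: real part} to the subobject $E_1$ and the quotient $E_3$. Otherwise $E=E_1$. In both cases \eqref{eq: mass} gives $c\,m(E)\le3|Z_s(E)|$. Therefore
\begin{equation}\label{eq: support}
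\|E\|\le\frac{3C}{c}\,|Z_s(E)|,
\end{equation}
where $C$ is the support constant of $\sigma$. This bound does not depend on $s$.

\smallskip
\noindent(Continuity.) By \eqref{eq: support}, there is a constant $C'$ such that
\[
|Z_s(A)-Z_{s'}(A)|\le C'\,|s-s'|\,|Z_{s'}(A)|
\]
for all $s,s'\ge0$ and all $Z_{s'}$-semistable $A\in\cH$. Let $0<\eta<1/2$ and suppose $C'|s-s'|<\sin\pi\eta$. Then $|\phi_s(A)-\phi_{s'}(A)|<\eta$ for all such $A$.

Let $E\in\cH$ be $Z_s$-semistable of phase $\phi$. Its first $Z_{s'}$-Harder--Narasimhan factor $A$ is a subobject, so $\phi_{s'}(A)<\phi_s(A)+\eta\le\phi+\eta$. Its last factor $B$ is a quotient, so $\phi_{s'}(B)>\phi-\eta$. Thus $d(\cP_s,\cP_{s'})\le\eta$, where $\cP_s$ is the slicing of $\sigma_s$. We conclude by (S2).
\end{proof}

\begin{lemma}\label{lem: end}
For $s\gg0$, we have $\cP_s(1/2,3/2]=\cA_U$.
\end{lemma}

\begin{proof}
The heart $\cA_U$ has finite length and finitely many simple objects. So for $s\gg0$ we have $\re Z_s<0$ on all its non-zero objects. Write $\cH=\langle\cF,\cT[-1]\rangle$ for a torsion pair $(\cT,\cF)$ in $\cA_U$.

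In $\cH$, the subcategory $\cF$ is closed under quotients, so $\cF\subset\cP_s(1/2,1]$. The subcategory $\cT[-1]$ is closed under subobjects, so $\cT[-1]\subset\cP_s(0,1/2)$. Hence $\cA_U\subset\cP_s(1/2,3/2]$. An inclusion between bounded hearts is an equality.
\end{proof}

\begin{theorem}\label{thm: transitive}
Every connected component of $\Stab(\cD)$ contains $\mathsf C(U)$ for some $U\in\Lift(T)$. The group $\Aut(\cD)$ acts transitively on the set of components. Hence
\[
\Stab(\cD)/\Aut(\cD)\simeq\Stab^\circ(\cD)/\Aut^\circ(\cD),
\]
where $\Aut^\circ(\cD)$ is the subgroup preserving $\Stab^\circ(\cD)$.
\end{theorem}

\begin{proof}
Start from any stability condition. Rotate it as in Lemma~\ref{lem: rotate}, follow the path of Proposition~\ref{prop: path} until $s\gg0$, and rotate once more. By Lemma~\ref{lem: end}, we arrive in $\mathsf C(U)$.

By Theorem~\ref{thm: classification}~(b), there is $F\in\Aut(\cD)$ with $F(\cA)=\cA_U$. Then $F(\mathsf C(\Gamma))=\mathsf C(U)$, so the given component is $F(\Stab^\circ(\cD))$. The last assertion follows because the components are open.
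\end{proof}

\subsection{Marked surfaces}
Let $(\mathbb S,\mathbb M)$ be a marked surface satisfying the hypotheses of \cite[Theorem 1.2 or Theorem 1.3]{BS15}. These cover closed surfaces of positive genus with at least two punctures, spheres with at least six punctures, and surfaces with non-empty boundary apart from a short list of small cases. Let $\cD(\mathbb S,\mathbb M)$ be the category attached there to the quiver with potential of a triangulation. Bridgeland and Smith identify the quotient of the distinguished component by the autoequivalences preserving it with a moduli space $\Quad_\heartsuit(\mathbb S,\mathbb M)$ of meromorphic quadratic differentials with simple zeros.

\begin{corollary}\label{cor: surfaces}
There is a homeomorphism
\[
\Stab\big(\cD(\mathbb S,\mathbb M)\big)\big/\Aut\big(\cD(\mathbb S,\mathbb M)\big)\simeq\Quad_\heartsuit(\mathbb S,\mathbb M).
\]
Thus, up to autoequivalence, every stability condition on $\cD(\mathbb S,\mathbb M)$ comes from a quadratic differential.
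\end{corollary}

\begin{proof}
The Jacobian algebra is finite dimensional, by \cite{LF09} if the boundary is non-empty and by \cite{La12} otherwise. So Theorem~\ref{thm: transitive} applies.
\end{proof}

\subsection{A conjecture}\label{subsec: conjecture}
By Theorem~\ref{thm: transitive}, the connectedness of $\Stab(\cD)$ itself is equivalent to the following statement, which we leave open.

\begin{conjecture}
For every $U\in\Lift(T)$, the set $\mathsf C(U)$ is contained in $\Stab^\circ(\cD)$.
\end{conjecture}

\end{document}
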